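# Limiting mobility edges of the tilt-induced quasiperiodic model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finite-size numerics suggest that a square lattice in a tilted cosine potential of strength $\lambda$ has mobility edges inside a Hofstadter-like spectrum. We prove that the infinite lattice has mobility edges, and we locate them at both ends of the range of tilt angles $0<\theta<\pi/4$, along sets of angles of density one. As $\theta\to0$ the edges tend to $E=\pm(\lambda-4)$, so the threshold is $\lambda=4$. States between the edges are exponentially localized, and there are no normalizable eigenstates outside them. As $\theta\to\pi/4$, a pair of edges converges to the band centre for every $\lambda>4$. There the gaps of the Harper spectrum cause delocalization at arbitrarily strong potentials. Whenever these edges are present, the spectrum has positive Lebesgue measure, so its fractal dimension is exactly one.

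## I. Introduction

Incommensurate lattices show two characteristic spectral structures. One is Hofstadter's hierarchy of gaps in Harper's equation. The other is the mobility edge (ME), an energy at which eigenstates cease to be localized. Lee and Kim [1] recently reported both in a square lattice with a tilted cosine potential, the tilt-induced quasiperiodic model (TQM). They diagonalized lattices of up to $80\times80$ sites and drew the ME where the inverse participation ratio equals $0.3$. They found an onset near $\lambda=6$, extended states at small tilt, mostly localized states at large tilt, and a fractal dimension of $0.8$–$1.0$. These data do not decide whether the infinite lattice has an ME, or where it lies.

Rigorous results are available for general wave vectors of the potential. For a fixed Diophantine wave vector and large enough $\lambda$, all states are localized [2–4]. Bourgain showed that point and continuous spectrum can coexist for a set of wave vectors of positive area [5]. That result does not locate an edge, and it does not cover the circle of wave vectors that defines the TQM. The exact two-dimensional MEs found recently rely on auxiliary sublattices [6]. For slowly varying potentials there is a semiclassical criterion for the edge [7], but it needs proof. In Harper's equation it predicts an edge that does not exist [8], and in one-frequency adiabatic problems exponentially small tunnelling terms decide the spectral type [9].

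Here we establish MEs in the infinite TQM and find their limiting positions (Sec. II). We pass to a dual chain with one slow and one fast phase (Sec. III) and compute its Lyapunov exponent without estimating any tunnelling term (Sec. IV). This gives delocalization at small tilt (Sec. V) and near the diagonal (Sec. VI). We then construct a complete set of localized states and obtain the fractal dimension (Sec. VII). Technical steps are proved in the Methods. No numerics are used.

## II. Tilt-dependent mobility edges

The Hamiltonian on $\ell^2(\mathbb Z^2)$ is

$$
(H_\phi\psi)_{n,m}=\psi_{n+1,m}+\psi_{n-1,m}+\psi_{n,m+1}+\psi_{n,m-1}+\lambda\cos2\pi(n\cos\theta+m\sin\theta+\phi)\,\psi_{n,m}. \tag{1}
$$

The phase $\phi$ fixes the position of the potential, and Ref. [1] takes $\phi=0$. The fraction of states in an energy set $W$ is $\mathcal N(W)=\int_0^1\langle0|1_W(H_\phi)|0\rangle\,d\phi$.

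We call $W$ *localized* if, for almost every $\phi$, its spectral subspace is spanned by exponentially decaying eigenstates. We call $W$ *delocalized* if it contains no eigenvalue of $H_\phi$ for any $\phi$.

Let $\delta$ be the distance from $\theta$ to the endpoint under discussion, $0$ or $\pi/4$. A statement holds for *most angles* if the proportion of angles with $\delta<\delta_0$ for which it fails tends to zero with $\delta_0$.

**Theorem 1.** Fix $\lambda>0$ and $\epsilon>0$. For most angles near $0$:

- (a) the set $|E|\ge\lambda-4+\epsilon$ is delocalized;
- (b) the set $|E|\le\lambda-4-\epsilon$ is localized.

**Theorem 2.** Fix $\lambda>4$. There is $E_0>0$ such that, for any $\epsilon>0$ and $0<\nu<1$, and for most angles near $\pi/4$:

- (a) the sets $\epsilon\le|E|\le E_0$ and $|E|\ge\lambda+\epsilon$ are delocalized;
- (b) the set $|E|\le\delta^\nu$ is localized.

There is also a finite set $\mathcal F$ with the following property.

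- (c) If $\mathcal K\subset(-1,1)\setminus\mathcal F$ is compact and $\lambda$ is large enough, then $\lambda\mathcal K$ is delocalized for most angles near $\pi/4$.

**Theorem 3.** In Theorem 1(b) with $\lambda>4+\epsilon$, and in Theorem 2(b), the localized part of the spectrum has positive Lebesgue measure. Hence the spectrum has Hausdorff and box-counting dimension $1$.

These windows contain states, because the moments of $\mathcal N$ are continuous in $\theta$. At $\theta=0$, $\mathcal N$ is the distribution of $\lambda\cos2\pi\phi+2\cos2\pi x_1+2\cos2\pi x_2$, which charges every subinterval of $(-\lambda-4,\lambda+4)$. At $\theta=\pi/4$ it is an average of Harper densities of states over couplings that pass through zero, so it charges every subinterval of $(-\lambda,\lambda)$. The shrinking window of Theorem 2(b) is treated in Sec. VII.

For example, at $\lambda=16$ and small tilt the edges approach $\pm12$. Near the diagonal the outcome is very different. If we first let $\theta\to\pi/4$ and then $\lambda\to\infty$, Theorem 2(c) shows that the fraction of localized states tends to zero.

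## III. Dual Harper-like chain

Put $\boldsymbol\alpha=(\cos\theta,\sin\theta)$ and $f(\mathbf x)=\sum\psi_{n,m}e^{2\pi i(nx_1+mx_2)}$. Then $H_\phi\psi=E\psi$ holds exactly when $u_k=e^{2\pi ik\phi}f(\mathbf x+k\boldsymbol\alpha)$ solves

$$
\tfrac{\lambda}{2}(u_{k+1}+u_{k-1})+\big[2\cos2\pi(x_1+k\alpha_1)+2\cos2\pi(x_2+k\alpha_2)\big]u_k=Eu_k \tag{2}
$$

for almost every $\mathbf x$. This is Aubry duality [10]. The chain has the same density of states as $H_\phi$, and its rotation number $\rho(E)$ satisfies $\mathcal N((-\infty,E])=1-2\rho(E)$.

Let $L(E)$ be its Lyapunov exponent, and let $1,\alpha_1,\alpha_2$ be rationally independent. *If $L(E)>0$, then $E$ is not an eigenvalue of any $H_\phi$.* Indeed, a nonzero $f\in L^2$ gives nonzero solutions with $\sum_k|u_k|^2/(1+k^2)<\infty$ on a set of $\mathbf x$ of positive measure. This contradicts Oseledets' theorem.

Near either endpoint we use a slow phase $s$ and a fast phase $x$, which advance by $\beta=(\sigma,\omega)$ per step. The transfer matrix is

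$$
A(s,x)=\begin{pmatrix}\mathcal E(s)-2g(s)\cos2\pi x&-1\\1&0\end{pmatrix}, \tag{3}
$$

with the following parameters.

| Case | $(x_1,x_2)$ | $\sigma$ | $\omega$ | $\mathcal E(s)$ | $g(s)$ |
|---|---|---|---|---|---|
| I: $\theta\to0$ | $(-s,x)$ | $1-\cos\delta$ | $\sin\delta$ | $\frac2\lambda(E-2\cos2\pi s)$ | $\frac2\lambda$ |
| II: $\theta\to\frac\pi4$ | $(x+s,x-s)$ | $\frac{\sin\delta}{\sqrt2}$ | $\frac{\cos\delta}{\sqrt2}$ | $\frac{2E}\lambda$ | $\frac4\lambda\cos2\pi s$ |

Freezing $s$ gives a Harper chain. We define its exponent $\Lambda(s)\ge0$ for complex $s$ as follows.

In Case I both frequencies tend to zero, and

$$
\Lambda(s)=\int_0^1\ell\big(\mathcal E(s)-2g\cos2\pi x\big)\,dx,\qquad \ell(a)=\int_0^1\ln|a-2\cos2\pi p|\,dp. \tag{4}
$$

Here $\ell(a)$ is the logarithm of the spectral radius of a unimodular $2\times2$ matrix with trace $a$. It vanishes exactly on $[-2,2]$.

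In Case II, $\Lambda(s)$ is the Lyapunov exponent of the frozen chain at frequency $\omega_0=1/\sqrt2$. It is continuous in the parameters [11,12].

In Methods A we define *$\gamma$-admissible* angles, which omit only a fraction $O(\gamma^{1/2})$ of all angles near an endpoint. We work with fixed $\gamma$ and small $\delta$. Since $\gamma$ is arbitrary, the conclusions hold for most angles.

**Proposition 1.** Let $E$ be any real energy in Case I, or an energy listed in Theorem 2(a) or (c) in Case II. Along any sequence of $\gamma$-admissible angles with $\delta\to0$, and of energies tending to $E$, the Lyapunov exponent converges to

$$
\mathcal L(E)=\int_0^1\Lambda(s)\,ds. \tag{5}
$$

By compactness, every closed set of such energies on which $\mathcal L>0$ is delocalized for small $\delta$.

## IV. Growth along the dual chain

The difficulty in Eq. (5) is cancellation. A solution that grows on one stretch of the chain might decay by the same amount on the next. To exclude this, we move the fast phase into the complex plane until the growth rate is positive everywhere, and then return by convexity. The complexification is due to Herman [13] and Avila [12]. The argument is related in spirit to the obstruction to analytic continuation in the Ten Martini proof [14].

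Fix a small $\tau>0$, and write $\Lambda(t)$, $g(t)$, $\mathcal E(t)$ for the values at $s=t+i\tau$. Set

$$
Y(t)=\Lambda(t)-\ln|g(t)|.
$$

This function is nonnegative (Methods B). We call $t$ *regular* if $\mathcal E(t)\notin[-2-2g,2+2g]$ in Case I, or if the frozen chain is uniformly hyperbolic in Case II. Regular points form an open set on which $\Lambda$ is positive and real analytic.

Fix a real $s_0$. For an interval $I$, let $M_I(x)$ be the ordered product of $A(s_0+k\sigma+i\tau,x+k\omega)$ over all $k$ with $s_0+k\sigma\in I$. Define

$$
u_I(\eta)=\sigma\int_0^1\ln\Big\|M_I\Big(x+\frac{i\eta}{2\pi}\Big)\Big\|\,dx,\qquad
U_I(\eta)=\int_I\big[\ln|g|+\max(Y,|\eta|)\big]\,dt.
$$

The function $u_I$ is convex, because $\ln\|M_I\|$ is subharmonic. We define the *deficit* by $D_I(\eta)=U_I(\eta)-\liminf u_I(\eta)$. All limits are taken along the sequence of Proposition 1.

**Lemma 1.**

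- (i) $\sigma\ln\|M_I(x+i\eta/2\pi)\|\le U_I(\eta)+o(1)$, uniformly in real $x$.
- (ii) $D_I(\eta)\le\int_I\max(Y-\eta,0)\,dt$ for $\eta\ge0$.
- (iii) $D_I(\eta)=0$ if $\bar I$ consists of regular points and $0\le\eta\le\min_{\bar I}Y$.

The proof is in Methods B.

To join intervals we use the avalanche principle [15]. Suppose that $A_1,\dots,A_m\in SL(2,\mathbb C)$ satisfy $\ln\|A_j\|\ge b>\ln m$ and $\ln\|A_j\|+\ln\|A_{j+1}\|-\ln\|A_{j+1}A_j\|<b/2$. Then

$$
\ln\|A_m\cdots A_1\|=\sum_{j=1}^{m-1}\ln\|A_{j+1}A_j\|-\sum_{j=2}^{m-1}\ln\|A_j\|+O(me^{-b}). \tag{6}
$$

**Lemma 2.** Split $I$ into consecutive intervals $I_1,\dots,I_m$ with $U_{I_j}(\eta)\ge\mu>0$. At this $\eta$,

$$
D_I\le\Big(1+\frac{4U_I}{\mu}\Big)\sum_jD_{I_j\cup I_{j+1}}.
$$

*Proof.* Put $X_j(x)=U_{I_j\cup I_{j+1}}-\sigma\ln\|M_{I_j\cup I_{j+1}}\|$. By Lemma 1(i), $X_j\ge-o(1)$. Its mean is at most $D_{I_j\cup I_{j+1}}+o(1)$.

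Markov's inequality gives $X_j\le\mu/4$ for all $j$, outside a set of measure $(4/\mu)\sum_jD_{I_j\cup I_{j+1}}+o(1)$. Off this set, Lemma 1(i) shows that Eq. (6) applies with $b=2\mu/(3\sigma)$. It yields $\sigma\ln\|M_I\|\ge U_I-\sum_jX_j-o(1)$. On the exceptional set we use $\ln\|M_I\|\ge0$. Integration proves the claim. ∎

The next lemma is the key step.

**Lemma 3.** Let $Y_*\ge0$, and suppose that $Y\le Y_*$ at every nonregular point of $\bar I$. Then

$$
D_I(0)\le Y_*\,\big|\{t\in I:Y(t)\le Y_*\}\big|.
$$

*Proof.* Take $\eta>Y_*$ such that $\{Y=\eta\}$ has measure zero. This excludes only countably many $\eta$.

The integrand of $U_I(\eta)$ is $\max(\Lambda,\ln|g|+\eta)$. It is positive at regular points because $\Lambda>0$ there. At the other points $\ln|g|+\eta>\Lambda\ge0$. It is therefore bounded below on $\bar I$ by some $c>0$.

Cut $I$ into pieces of length $r$ and consider adjacent pairs.

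- If $Y>\eta$ on the closed pair, its deficit vanishes by Lemma 1(iii).
- If $Y<\eta$ on the closed pair, its deficit vanishes by Lemma 1(ii).
- The remaining pairs meet the compact null set $\{Y=\eta\}\cap\bar I$, so there are $o(1/r)$ of them. Near this set $Y$ is smooth, so each has deficit $O(r^2)$ by Lemma 1(ii).

Lemma 2 with $\mu=cr$ gives $D_I(\eta)=o(1)$ as $r\to0$. Hence $u_I(\eta)\to U_I(\eta)$.

For two such values $\eta<\eta'$, convexity gives

$$
u_I(0)\ge u_I(\eta)-\eta\,\frac{u_I(\eta')-u_I(\eta)}{\eta'-\eta}.
$$

The limit of the right side is at least $U_I(0)-\eta\,|\{t\in I:Y\le\eta'\}|$. Let $\eta'\downarrow Y_*$. ∎

Proposition 1 now reduces to a local condition.

**Condition (C).** For each small $\tau$ there is $r$, the reciprocal of an integer, such that

$$
\mu=\min_{|J|=r}\int_J\Lambda\,dt>0,\qquad d=\sup_{|J|=2r}D_J(0),\qquad \frac{d}{r\mu}\to0\ \text{ as }\tau\to0,
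$$

uniformly in $s_0$.

Assume (C). Let $L_n(\tau)$ be the average over both phases of $n^{-1}\ln\|\cdot\|$ for the $n$-step product, and write $L_n=L_n(0)$. Fix an integer $K$ and put $n=\lceil K/\sigma\rceil$. Apply Lemmas 1(i) and 2 to $I=[s_0,s_0+K)$ and average over $s_0$. Every limit point of $L_n(\tau)$ then lies within $O(Kd/r\mu)$ of $\int_0^1\Lambda(t)\,dt$.

The function $L_n(\tau)$ is convex, with slopes at most $2\pi$ in modulus, since $A$ has degree one in $e^{\pm2\pi is}$. Letting $\tau\to0$ gives

$$
L_{\lceil K/\sigma\rceil}\longrightarrow\mathcal L(E)\quad\text{for every fixed }K. \tag{7}
$$

Methods C deduces Proposition 1 from Eq. (7). It remains to verify (C).

## V. Mobility edge at small tilt

In Case I, $\operatorname{Im}\mathcal E(t)=(4/\lambda)\sin2\pi t\,\sinh2\pi\tau$. A nonregular point $t_0$ must therefore lie in $\frac12\mathbb Z$. Near it,

$$
\mathcal E(t)=\xi+ib,\qquad |b|\asymp|t-t_0|,\qquad \xi=\mathcal E(t_0)+O(|t-t_0|^2).
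$$

By Eq. (4), $\Lambda=\int\ln|\mathcal E-y|\,w(y)\,dy$, where $w$ is a convolution of two arcsine densities. The density $w$ is bounded below on its support $[-2-2g,2+2g]$, which contains $\mathcal E(t_0)$. It also belongs to $L^4$, by Young's inequality.

Moving from $\xi$ to $\xi+ib$ increases $\Lambda$ by

$$
\frac12\int\ln\Big(1+\frac{b^2}{(\xi-y)^2}\Big)w(y)\,dy\ge c|b|.
$$

Moving from $\mathcal E(t_0)$ to $\xi$ changes $\Lambda$ by $O(|\xi-\mathcal E(t_0)|^{3/4})$, by Hölder's inequality. Since $g$ is constant,

$$
Y(t)-Y(t_0)\ge c|t-t_0|-C|t-t_0|^{3/2}>0
$$

for $t\ne t_0$ near $t_0$.

Lemma 3 with $Y_*=Y(t_0)$ shows that short intervals containing $t_0$ have zero deficit. Short regular intervals have zero deficit by Lemma 1(iii). Thus (C) holds with $d=0$, and

$$
\mathcal L(E)=\iint\operatorname{arccosh}\max\Big(1,\frac{|E-2\cos2\pi x_1-2\cos2\pi x_2|}{\lambda}\Big)\,dx_1dx_2. \tag{8}
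$$

This is positive exactly when $|E|>\lambda-4$, which proves Theorem 1(a). Equation (8) is the value suggested by the semiclassical criterion of Ref. [7].

## VI. Mobility edge near the diagonal

In Case II put $g_0=4/\lambda<1$. We first solve the frozen chain at the band centre, using the chiral gauge of Harper's equation [16].

Let $q=e^{2\pi i\omega_0}$, with $q^{1/2}=e^{\pi i\omega_0}$. At $\mathcal E=0$ we seek $u_k=i^kf(x+k\omega_0)$ with

$$
f(x)=\sum_n(-i)^nq^{n^2/2}h_ne^{2\pi inx},\qquad F(w)=\sum_nh_nw^n.
$$

The recurrence becomes

$$
F(qw)\,(1-gq^{-1/2}/w)=F(w/q)\,(1-gq^{-1/2}w).
$$

Taking logarithms gives the solution

$$
\ln F(w)=\sum_{n\ge1}\frac{i\,g^nq^{-n/2}}{2n\sin2\pi n\omega_0}\,(w^n+w^{-n}). \tag{9}
$$

Since $|\sin2\pi n\omega_0|\ge c/n$, the function $f$ is holomorphic in $\zeta_\pm=ge^{\pm2\pi ix}$ for $|\zeta_\pm|<1$.

For real $g$ and $|w|=1$, Eq. (9) gives $F(qw)\overline{F(w)}=(1-gq^{-1/2}/w)^{-1}$, which has mean $1$. The constant Wronskian $\operatorname{Im}(u_1\bar u_0)$ therefore equals $1$. The real part and minus the imaginary part of $(u_0,u_{-1})$ form a matrix $B\in SL(2,\mathbb R)$. It conjugates the chain to $R_{1/4}$, where $R_p$ denotes rotation by $2\pi p$. The matrix $B$ extends holomorphically in $\zeta_\pm$.

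Taking the real part of Eq. (9) also gives

$$
\Gamma(g^2):=\int_0^1|f|^2dx=\sum_{n\ge0}b_n^2g^{2n},\qquad
\sum_{n\ge0}b_n\zeta^n=\exp\sum_{n\ge1}\frac{\zeta^n}{2n\cos\pi n\omega_0}. \tag{10}
$$

The $b_n$ are real and $b_1\ne0$, so $\Gamma'>0$ on $[0,1)$.

For small $\mathcal E$, Methods D turns this solution into a normal form. The frozen chain is conjugate to

$$
R_{\varrho(g^2)}e^{X(g,x)},\qquad \varrho=\frac14-\frac{\mathcal E}{4\pi}\Gamma(g^2)+O(\mathcal E^2),\qquad X=O(\mathcal E^2|g|^{12}). \tag{11}
$$

These functions are holomorphic for $|g|\le(1+g_0)/2$ and real for real arguments. In the setting of Theorem 2(c), where $g_0$ is small, the same form holds with $\varrho'(0)\ne0$ and $X=O(|g|^{12})$.

**Bounds on the frozen exponent.** Write $g=g'+ig''$ on the line $\operatorname{Im}s=\tau$. Then $|\operatorname{Im}\varrho|\asymp|\varrho'(0)g'g''|$. Up to a small error, Eq. (11) is a real matrix followed by the rotation $R_{i\operatorname{Im}\varrho}$.

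Real unimodular matrices preserve the form $\operatorname{Im}(v_1\bar v_2)$ on $\mathbb C^2$. The imaginary rotation changes this form with a fixed sign, by at least $c|\operatorname{Im}\varrho|\,\|v\|^2$.

The error $X(g,x)-X(g',x)$ is $O(\mathcal E^2|g|^{11}|g''|)$, without the factor $\mathcal E^2$ in case (c). Its part proportional to $|g'|^{11}|g''|$ is absorbed by $|\operatorname{Im}\varrho|$, once $E_0$ is small or, in case (c), once $g_0$ is small. The form therefore defines an expanding invariant cone, and

$$
c|g'g''|-C|g''|^{12}\le\Lambda\le C|g'g''|+C|g|^{12}. \tag{12}
$$

The point is regular whenever the left side is positive. The upper bound is the norm bound for Eq. (11). The constants do not depend on $\tau$.

**Verification of (C).** On the line we have

$$
|g'g''|\asymp\tau\operatorname{dist}(t,\tfrac14\mathbb Z),\qquad |g''|\le C\tau|\sin2\pi t|,\qquad |g|^2=g_0^2(\cos^22\pi t+\sinh^22\pi\tau).
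$$

There are thus two kinds of nonregular points.

The first kind is $t_0\in\frac12\mathbb Z$. There $g$ is real with $|g|<1$, and $\mathcal E$ lies in the Harper spectrum, so $\Lambda(t_0)=0$ [11]. Also $|g|$ has a strict local maximum at $t_0$. Hence $Y(t)>Y(t_0)$ nearby, and Lemma 3 gives zero deficit.

The second kind lies within $C\tau^{11}$ of some $t_1\in\frac14+\frac12\mathbb Z$. At such points Eq. (12) gives

$$
Y\le Y_*:=-\ln|g(t_1)|+C\tau^{12}.
$$

Choose $r$ to be a small constant times $\tau^3$. For $|t-t_1|\le3r$ we have $\ln|g(t)/g(t_1)|\le C|t-t_1|^2/\tau^2$, and so

$$
Y(t)\ge-\ln|g(t_1)|+\tfrac c2\tau|t-t_1|-C\tau^{12}.
$$

In this range the set $\{Y\le Y_*\}$ has measure $O(\tau^{11})$. Lemma 3 gives $d=O(\tau^{11}\ln(1/\tau))$. Equation (12) gives $\mu\ge c\tau r^2\asymp\tau^7$. Hence $d/r\mu\to0$, which is (C).

For $|E|>\lambda$ no normal form is needed. The operator $\mathcal E-\Delta$ is definite, where $\Delta$ is the nearest-neighbour hopping. For nonreal $g$, the operator $g^{-1}(\mathcal E-\Delta)-2\cos2\pi(x+k\omega_0)$ then has a definite imaginary part and is invertible. The frozen chain is therefore uniformly hyperbolic. Only nonregular points of the first kind can occur, and $d=0$.

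**Positivity of $\mathcal L$.** If $|E|>\lambda$, then $\Lambda>0$ near $g=0$.

In the other cases, the frozen rotation number at real $g$ is $\varrho(g^2)+O(g^{12})$, which is not constant. It therefore crosses the label of a Harper gap as $g$ varies in $(0,g_0)$. All these gaps are open for a Diophantine frequency and $0<g<1$ [17], and their edges move continuously with $g$. So $\mathcal E$ lies inside a gap for an interval of $g$, on which $\Lambda>0$.

This proves Theorem 2(a) and (c). The gaps of the Harper spectrum are what make $\mathcal L$ positive, and hence what delocalize these states.

## VII. Localized states and fractal dimension

Let $W$ be the window of Theorem 1(b) or 2(b). Methods D shows that, for every $m$ and all small $\delta$, the matrices (3) with $E\in W$ are conjugate to

$$
R_{\bar p}\,e^{X},\qquad \bar p\ \text{constant},\qquad |X|\le\delta^m\ \text{ on a complex strip of width }\delta^2. \tag{13}
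$$

We use Eliasson's reducibility theorem [18] in its quantitative form [4,19].

> Let $\|k\cdot\beta'\|\ge\gamma|k|^{-5}$ for all nonzero $k\in\mathbb Z^2$, where $\|\cdot\|$ is the distance to $\mathbb Z$. There are $c(\gamma)>0$ and an absolute constant $C_0$ with the following property. Suppose that an analytic $SL(2,\mathbb R)$ cocycle over $\beta'$ is within $c(\gamma)h^{C_0}$ of a constant rotation on a strip of width $h<1$. Suppose also that its rotation number $\rho'$ satisfies $\inf_k(1+|k|)^5\|2\rho'-k\cdot\beta'\|>0$. Then it is analytically conjugate, on the doubled torus, to a constant rotation.

Admissibility provides an integer $Q\le\delta^{-2}$ for which $\beta'=Q\beta$ satisfies the frequency condition. Take $m>2C_0+3$. The theorem then applies to the $Q$-step iterate of Eq. (13), for almost every value of $\rho(E)$.

**Eigenstates.** Define $(\mathcal Av)(\mathbf x)=A(\mathbf x-\boldsymbol\alpha)v(\mathbf x-\boldsymbol\alpha)$. We have obtained an analytic vector $v$ on a finite cover of the torus, with $v,\bar v$ independent and $\mathcal A^Qv=e^{2\pi i\xi}v$. For almost every $\rho$, the number $\xi$ is rationally independent of $1,\alpha_1,\alpha_2$.

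Such a $v$ is unique up to a constant. If $av+b\bar v$ is another solution, then $a$ is invariant under the shift and hence constant. The function $b$ is an eigenfunction of the shift with eigenvalue $e^{\pm4\pi i\xi}$, so $b=0$.

It follows that $\mathcal A$ and the integer translations multiply $v$ by constants. After multiplying $v$ by a plane wave, we may assume that it is periodic and that its real frame has degree zero. Then $\mathcal Av=e^{\pm2\pi i\rho(E)}v$. By Eq. (2), the Fourier coefficients of the first components of $v$ and $\bar v$ are exponentially decaying eigenstates of $H_{\pm\rho(E)}$ with energy $E$.

**Completeness.** We follow the counting idea of Ref. [3]. Let $\Theta=\{\phi:\|\phi\|\in\rho(W)\}$, so that $|\Theta|=\mathcal N(W)$. Almost every $\phi\in\Theta$ determines one energy $E(\phi)\in W$ with $\rho(E(\phi))=\|\phi\|$. The projection $\Pi_\phi$ of $H_\phi$ onto this energy has trace at least $1$.

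For almost every $\phi$, the energies $E(\phi+\mathbf n\cdot\boldsymbol\alpha)$ with $\phi+\mathbf n\cdot\boldsymbol\alpha\in\Theta$ are distinct eigenvalues of $H_\phi$. By translation covariance, their total weight at the origin has average

$$
\int_\Theta\operatorname{tr}\Pi_\phi\,d\phi\ge|\Theta|=\mathcal N(W).
$$

The right side is the average weight of the whole window, so equality holds. These eigenvalues are therefore simple and exhaust the spectral measure of the origin in $W$. By translation the same holds at every site. This proves Theorems 1(b) and 2(b).

**Fractal dimension.** For $\mathcal N$-almost every $E\in W$, all solutions of Eq. (2) are bounded, for every $\mathbf x$. Spectral measures are absolutely continuous on such a set of energies [20]. Hence $\mathcal N$ is absolutely continuous on $W$.

In Case I, $\mathcal N(W)>0$ by Sec. II. In Case II, one averaging step of Methods D gives

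$$
\rho(E)=\frac14-\frac{\mathcal E}{4\pi}\int_0^1\Gamma(g(s)^2)\,ds+O(\mathcal E^2+\delta),
$$

so $\mathcal N(W)\asymp\delta^\nu>0$. A nonzero absolutely continuous measure has support of positive length. This proves Theorem 3.

## VIII. Conclusion

The infinite TQM has mobility edges for every $\lambda>4$. They approach $\pm(\lambda-4)$ at small tilt, and a pair of them collapses to the band centre near the diagonal. In both regimes the spectrum has dimension one, so box-counting values below one describe a finite range of scales. Finite lattices can miss this behaviour. At $\theta=0.04\pi$, for instance, one period of the potential along the first axis already spans about $127$ sites.

The results have limits. They are asymptotic and give no numerical bound on $\delta$, so they do not cover intermediate angles. Localization is proved for almost every $\phi$. On the delocalized side we prove that the spectrum is purely continuous, but not that it is absolutely continuous. At moderate $\lambda$, the range $E_0<|E|\le\lambda$ near the diagonal remains open. We also do not prove that the localized spectrum is a Cantor set.

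## IX. Methods

### A. Admissible angles

For $\delta$ in the dyadic interval $J=(2^{-j-1},2^{-j}]$, put $Q=4^j$. The angle is $\gamma$-admissible if

$$
\|Q\,k\cdot\beta\|\ge\gamma|k|^{-5}\quad\text{for all }k\in\mathbb Z^2\setminus\{0\}.
$$

Modulo $1$, $Qk\cdot\beta$ is a sinusoid in $\delta$ with amplitude at least $c|J|^{-2}$. Put $\kappa=\gamma|k|^{-5}$, and delete a $\kappa^{1/2}|J|$-neighbourhood of its critical points. On the rest of $J$, the derivative is piecewise monotone and at least $c\kappa^{1/2}/|J|$ in modulus. The inequality therefore fails on a set of length at most

$$
C\kappa^{1/2}|J|+C\kappa\big(|J|+\kappa^{-1/2}|J|\big)=O(\kappa^{1/2}|J|).
$$

Summing over $k$ gives an excluded fraction $O(\gamma^{1/2})$.

For $0<|k|\le\delta^{-1/3}$ and small $\delta$, we have $\|k\cdot\beta\|\ge\sigma$. This is immediate if $k_2=0$. Otherwise $\|k_2\omega\|$ dominates $|k_1|\sigma$, being at least $\delta/2$ in Case I and $c\delta^{1/3}$ in Case II. For larger $|k|$, admissibility gives $\|k\cdot\beta\|\ge\gamma\delta^2|k|^{-5}$. Thus, for small $\delta$,

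$$
\|k\cdot\beta\|\ge\sigma|k|^{-11}\quad\text{for all }k\ne0. \tag{14}
$$

### B. Proof of Lemma 1

**Part (ii).** Let $n$ be the number of factors in $M_I$. The upper left entry of $M_I$ is a Laurent polynomial of degree $n$ in $e^{2\pi ix}$. Its extreme coefficients have modulus $\prod_k|g_k|$. Jensen's formula gives $u_I(\eta)\ge\int_I(\ln|g|+\eta)\,dt-o(1)$, which is (ii).

**Part (i), Case II.** The frozen exponent at height $\eta$ is convex and piecewise linear in $\eta$, with integer slopes [12]. It is even, by reversal of the chain, and it equals $\ln|g|+|\eta|$ for large $|\eta|$. It therefore equals $\max(\Lambda,\ln|g|+|\eta|)$. In particular $Y\ge0$.

By unique ergodicity, this rate bounds the growth of sufficiently long frozen products uniformly in $x$, up to any given error [21]. A bound at a fixed length persists under small changes of $t,\sigma,\omega$ and $E$. Compactness and submultiplicativity give (i).

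**Part (i), Case I.** By submultiplicativity, it suffices to treat short intervals with an error $o(|I|)$. Up to sign, the entries of $M_I$ are determinants of matrices of size $n\simeq|I|/\sigma$,

$$
P=V-T-T^\dagger-g(zZ+z^{-1}Z^{-1}).
$$

Here $T$ is the truncated forward shift, $Z=\operatorname{diag}(e^{2\pi ik\omega})$, $V=\operatorname{diag}\mathcal E(s_0+k\sigma)$, and $|z|=e^{-\eta}$.

Take a polynomial $G$ with $G(0)=0$. Define $\Phi$ by $w\Phi'(w)=G(w)$, and put

$$
S=\exp\frac{\Phi(T)}{2\pi i\omega}.
$$

We compute the effect of conjugation by $S$ on each term of $P$.

- The exact relation $ZT=e^{2\pi i\omega}TZ$ gives $SZ^{\pm1}S^{-1}=e^{\mp G(T)}Z^{\pm1}+o(1)$ in norm.
- The same relation with $\sigma$ in place of $\omega$ gives $SVS^{-1}=V+O(\sigma/\omega)=V+o(1)$.
- The matrix $S$ commutes with $T$.
- Since $S$ is triangular and Toeplitz, $[S,T^\dagger]$ is supported on one row and one column. Thus $ST^\dagger S^{-1}-T^\dagger$ has rank at most two and norm $e^{O(1/\omega)}=e^{o(n)}$.

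Let

$$
\tilde P=V-T-T^\dagger-g\big(ze^{-G(T)}Z+z^{-1}e^{G(T)}Z^{-1}\big).
$$

Interlacing of singular values gives, for each fixed $\kappa>0$,

$$
\ln|\det P|\le\tfrac12\operatorname{tr}\ln(\tilde P^\dagger\tilde P+\kappa)+o(n).
$$

The matrices $T,Z,V$ and their adjoints commute up to terms of small norm or bounded rank. Since $n\omega\to\infty$, normalized traces of their monomials converge to averages over independent uniform variables. In these averages $T$ becomes $e^{2\pi ip}$, $Z$ becomes $e^{2\pi ix}$, and $V$ becomes $\mathcal E(t)$ with $t\in I$.

Approximate the logarithm by polynomials, pass to the limit, and then let $\kappa\to0$. Jensen's formula for the $x$ integral gives, uniformly in $\arg z$,

$$
\limsup\sigma\ln|\det P|\le\int_Idt\int_0^1dp\,\Big[\ln g+\max\big(\ell_t(p),|h(p)|\big)\Big], \tag{15}
$$

where

$$
\ell_t(p)=\ell\Big(\frac{\mathcal E(t)-2\cos2\pi p}{g}\Big),\qquad h(p)=\eta+\operatorname{Re}G(e^{2\pi ip}).
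$$

Exchanging the integrals in Eq. (4) shows that $\int\ell_t\,dp=Y(t)$, so $Y\ge0$.

The function $h$ is an arbitrary real trigonometric polynomial with mean $\eta$. Fix $t\in I$. If $|\eta|<Y(t)$, let $h$ approximate $\eta\ell_t/Y(t)$. Otherwise let it approximate $\pm(\ell_t+|\eta|-Y(t))$, with the sign of $\eta$. The right side of Eq. (15) is then $U_I(\eta)+o(|I|)$.

**Part (iii).** On a regular interval there is a continuous frame in which the frozen matrices are diagonal and hyperbolic. In Case I it is the eigenbasis of $A$. In Case II it is the invariant splitting, with an adapted norm.

In this frame the true matrices differ from the diagonal ones by $o(1)$, so they preserve a narrow cone. The logarithm of the expanding entry has $x$-average $\Lambda(t)$. Hence $u_I(0)\to U_I(0)$.

For $0<\eta\le\min Y$, convexity and part (i) give

$$
u_I(\eta)\ge2u_I(0)-u_I(-\eta)\ge U_I(0)-o(1)=U_I(\eta)-o(1).\qquad\blacksquare
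$$

### C. From finite to infinite length

We use the large deviation theorem of Ref. [22]. Suppose that $\|k\cdot\beta\|>\kappa$ for $0<|k|<K_0$, and that $n>K_0/\kappa$. Then $n^{-1}\ln\|\cdot\|$ for the $n$-step product is within $CK_0^{-c}$ of $L_n$, outside a set of measure $e^{-cK_0^c}$. The constants are uniform in our bounded family of cocycles.

Put $K=n\sigma$. By Eq. (14) we may take $K_0=K^{1/13}$.

Assume that $\mathcal L(E)>0$, that $L_n\ge\mathcal L/2$, and that $L_n-L_{2n}\le\mathcal L/20$. If $K$ is large in terms of $\mathcal L$, then Eq. (6) applies to $m$ consecutive blocks of length $n$, for $m=\lceil K\rceil$ and $m=2\lceil K\rceil$. The exceptional set has measure $O(Ke^{-cK^{c/13}})$. Averaging gives

$$
|L_{mn}-(2L_{2n}-L_n)|\le C/K.
$$

Repeat with $\lceil K\rceil n$ in place of $n$. Each step at least squares $K$, so the errors are summable and the assumptions persist. We obtain $L\ge2L_{2n}-L_n-C/K$.

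By Eq. (7), $\liminf L\ge\mathcal L-C/K$ for every large $K$. Subadditivity gives $L\le L_n$, which also covers the case $\mathcal L=0$. This proves Proposition 1.

### D. Averaging

The procedure is standard, and Ref. [23] uses a similar one near rational frequencies. All conjugations are real for real arguments and have degree zero. Write $\mathsf J=R_{1/4}$.

Consider a cocycle $R_pe^X$ over $\beta$, with $X$, $p-p_0$ and $\beta-\beta_0$ of size $O(\kappa)$ on a fixed strip. There are two cases.

- In Case I, $\beta_0=0$, and $p_0(s,x)$ is a function with $2p_0$ bounded away from $\mathbb Z$.
- In Case II, $\beta_0=(0,\omega_0)$ and $p_0=1/4$.

Let $\langle X\rangle$ be the coefficient of $\mathsf J$ in $X$, averaged over $x$ in Case II. We solve

$$
R_{-p_0}\,\Psi(\cdot+\beta_0)\,R_{p_0}-\Psi=X-\langle X\rangle\mathsf J. \tag{16}
$$

In Case I the divisors are $1-e^{\pm4\pi ip_0}$. In Case II they are at least $c/(1+|n|)$ on the $n$th harmonic in $x$. Thus $\Psi=O(X)$ on a slightly narrower strip. Conjugation by $e^\Psi$ replaces $p$ by $p+\langle X\rangle/2\pi$, and replaces $X$ by a term of size $O(\kappa X)$.

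**Proof of Eq. (11).** Conjugating the frozen chain by $B$ gives $R_{1/4}e^X$ with

$$
X=-\mathcal E\,B^{-1}\begin{pmatrix}0&0\\1&0\end{pmatrix}B,\qquad \langle X\rangle=-\tfrac12\mathcal E\,\Gamma(g^2).
$$

One averaging step preserves holomorphy in $\zeta_\pm$ on a slightly smaller bidisc, and leaves $X=O(\mathcal E^2)$.

Now remove the Taylor terms of $X$ in $\zeta_\pm$ of degrees $0,\dots,11$, one degree at a time. Degree zero is removed by a constant conjugation. For the other degrees we solve Eq. (16) with $p_0=\varrho(0)$, and absorb the multiples of $(\zeta_+\zeta_-)^j\mathsf J=g^{2j}\mathsf J$ into $\varrho$. This requires only

$$
2\varrho(0)\notin n\omega_0+\mathbb Z\quad\text{for }|n|\le11,
$$

which holds when $\varrho(0)$ is near $1/4$.

For Theorem 2(c), let $\mathcal F$ consist of $0$ and the numbers $\pm\cos\pi n\omega_0$ with $|n|\le11$. At $g=0$ the chain is conjugate to a rotation with $\mathcal E=2\cos2\pi\varrho(0)$. For $E/\lambda\in\mathcal K$ we can therefore remove the Taylor terms directly.

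Put $a_j=2\cos2\pi(\varrho+j\omega_0)$. Second-order perturbation theory for the Fourier coefficients of the Bloch solution gives

$$
\mathcal E=a_0+g^2\,\frac{2a_0(1-\cos2\pi\omega_0)}{(a_0-a_1)(a_0-a_{-1})}+O(g^4).
$$

Hence $\varrho'(0)\ne0$ when $\mathcal E\ne0$.

**Proof of Eq. (13).** In Case I, the trace of $A$ stays in a compact subinterval of $(-2,2)$ for $E\in W$. Conjugating $A$ pointwise to a rotation puts it in the form above with $\kappa=\delta$. In Case II, conjugation by $B(g(s),x)$ does so with $\kappa=\delta^\nu$. Finitely many averaging steps give $R_pe^X$ with $X=O(\delta^{m+1})$.

Let $\bar p$ be the mean of $p$. Solve $\chi(\cdot+\beta)-\chi=p-\bar p$ for the harmonics $|k|\le\delta^{-1/3}$. By Methods A the divisors are at least $c\delta^2$, so $\chi$ and its derivatives are $O(\delta^{-2})$. The discarded harmonics are $O(e^{-c\delta^{-1/3}})$.

On a strip of width $\delta^2$ we have $\operatorname{Im}\chi=O(1)$, so $R_\chi$ is bounded there. Conjugation by $R_\chi$ gives Eq. (13). ∎
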